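\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\S{\mathbb{S}}
\def\L{\mathcal{L}}
\def\p{\partial}
\def\phi{{\varphi}}
\def\eps{{\varepsilon}}
\DeclareMathOperator{\divergence}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Topological change in generic mean curvature flow]{Generic mean curvature flow changes topology only at cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E10}

\begin{abstract}
We study mean curvature flow of closed hypersurfaces in $\R^{n+1}$ by means of smooth graphical flows in $\R^{n+2}$. For almost every member of a family of parallel hypersurfaces, we prove that the flow changes its topology, and becomes extinct, only at multiplicity one cylindrical singularities. There is no assumption on the dimension, the entropy or the sign of the curvature.

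As an application, we obtain a sharp lower bound for the entropy of a closed hypersurface in terms of its homology, and the low-entropy Schoenflies theorem in all remaining dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Hypersurfaces move by mean curvature flow if their normal velocity is the mean curvature vector. For the graphs of functions $U(\cdot,t)$ this is the equation
\begin{equation}\label{GMCF}\tag{GMCF}
 \p_tU=\sqrt{1+|DU|^2}\,\divergence\left(\frac{DU}{\sqrt{1+|DU|^2}}\right).
\end{equation}
Ecker and Huisken \cite{EH} proved that entire graphs stay smooth for all time. S\'aez and Schn\"urer \cite{SS} and Maurer \cite{Ma} extended this to complete graphs over domains. They showed that the moving domain, the shadow of the graph, is a weak solution of mean curvature flow in one dimension less. The shadow changes its topology and eventually disappears, although the graph never becomes singular. In this article the smoothness of graphs is used to find out which singularities cause these events.

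Huisken's genericity conjecture \cite[Problem 8]{IlP} predicts that a generic flow has only spherical and cylindrical singularities. In $\R^3$ it was proved by Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS,CCS} and by Bamler and Kleiner \cite{BK}; see \cite{DHS} for a recent refinement. Chodosh, Mantoulidis and Schulze \cite{CMS} proved it in $\R^4$, $\R^5$ and $\R^6$ under entropy bounds. In general one has to reckon with tangent flows of higher multiplicity, with singular shrinkers, and with stable minimal cones. We prove the topological content of the conjecture in every dimension.

Let $M\subset\R^{n+1}$, $n\ge2$, be a smooth closed embedded hypersurface. Let $d$ be its signed distance function, positive inside, and let $s_0>0$ be so small that $d$ is smooth on $\{|d|<4s_0\}$. Put $u_0=\zeta\circ d$, where $\zeta$ is smooth, $\zeta(s)=s$ for $|s|\le 2s_0$, $\zeta'>0$ for $|s|<3s_0$, and $\zeta'=0$ otherwise. Let $u\colon\R^{n+1}\times[0,\infty)\to\R$ be the solution of the level set equation with initial data $u_0$ \cite{CGG,ES}. For $|s|<s_0$ the set $\{u=s\}$ is the level set flow of the parallel hypersurface $M^s=\{d=s\}$.

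We call $s$ \emph{extremal} if it is the value of $u$ at a local maximum or minimum with $t>0$. There are only countably many extremal values. For all other $s$, the avoidance property in \cite[Section 3]{Ma} identifies $\{u>s\}$ with the spacetime shadow of any complete graph over the region bounded by $M^s$.

A point $X\in\{u=s\}$ with $t>0$ is \emph{regular} if $\{u=s\}$ is a smooth flow near $X$. It is a \emph{cylindrical singularity of type} $j\in\{1,\dots,n\}$ if a sequence of parabolic blow-ups of $\{u=s\}$ at $X$ converges for $t<0$, smoothly and with multiplicity one, to a shrinking $\S^j\times\R^{n-j}$. For a subset $W$ of spacetime we write $W(a,b)=W\cap\{a<t<b\}$. The main result reads as follows.

\begin{theorem}\label{thm main}
For almost every $s\in(-s_0,s_0)$ the level set flow of $M^s$ has the following properties. Let $W$ be $\{u>s\}$ or $\{u<s\}$, and let $0\le a<b\le\infty$.
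\begin{enumerate}[(i)]
\item Let $a<a'<b$ and $k\ge1$. If there is no cylindrical singularity of type $j<k$ at a time in $[a',b)$, then the pair $(W(a,b),W(a,a'))$ is $k$-connected.
\item If there is no cylindrical singularity at a time in $(a,b)$, then the inclusion $W(a',b')\subset W(a,b)$ is a homotopy equivalence whenever $a\le a'<b'\le b$.
\item Every point of the flow at its extinction time is a cylindrical singularity.
\end{enumerate}
\end{theorem}

For mean convex flows, the relation between homotopy groups and types of cylinders in (i) is due to White \cite{W13}. There all singularities are cylindrical \cite{W03,W15}. Theorem \ref{thm main} does not exclude other singularities, so it does not settle Huisken's conjecture. It says that, whatever they are, they cannot change the topology. Part (iii) identifies the singularities at which a generic shadow disappears; compare the first open problem in \cite{SS}.

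The proof is given in Section \ref{sec top}. It rests on the next result, which holds for all but countably many levels and is the subject of Section \ref{sec cyl}.

\begin{theorem}\label{thm critical}
Suppose $s\in(-s_0,s_0)$ is not extremal, and $X\in\{u=s\}$, $t>0$, is neither regular nor a cylindrical singularity. Then the Lipschitz constant of $u$, in space and time, on the ball of radius $r$ about $X$ tends to zero as $r\to0$.
\end{theorem}

In Section \ref{sec entropy} we apply the method to the entropy of Colding and Minicozzi \cite{CM},
\[
 \lambda(M)=\sup_{x_0,\ \tau>0}\,(4\pi\tau)^{-n/2}\int_Me^{-|x-x_0|^2/4\tau}.
\]
The numbers $\lambda_j=\lambda(\S^j)=\lambda(\S^j\times\R^l)$ decrease strictly in $j$ \cite{St}.

\begin{theorem}\label{thm entropy}
Let $M\subset\R^{n+1}$ be smooth, closed, connected and embedded, and suppose $\lambda(M)\le\lambda_k$ for some $1\le k\le n-1$. Then
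\[
 H_i(M;\Z)=0\qquad\text{for } n-k\le i\le k .
\]
If $k=n-2$, then $\pi_1(M)$ is free. If $k=n-1$, then $M$ is a homotopy sphere, and for $n\ge5$ it is smoothly isotopic to a round sphere.
\end{theorem}

The isotopy statement was known for $n=2,3$ by Bernstein and Wang \cite{BW1,BW2} (see also \cite{CCMS}) and for $n=4,5$ by \cite[Corollary 1.5]{CMS}. It therefore now holds in every dimension. A homological entropy bound in all dimensions was proved for self-shrinkers by Hershkovits and White \cite{HW}.

\begin{example}
The boundary of a thin tube around a round $\S^{n-k}$ is diffeomorphic to $\S^{n-k}\times\S^k$, and its entropy tends to $\lambda_k$ as the tube gets thinner. So the constant in Theorem \ref{thm entropy} is sharp for $n/2\le k\le n-1$. Angenent's shrinking torus \cite{Ang} shows that exceptional values of $s$ cannot be avoided in Theorem \ref{thm main}.
\end{example}

The proofs use the graphical approximation of Evans and Spruck \cite{ES}. The vertical component of the normal gives a positive Jacobi field $w$, and the time derivative of the approximating function is $H/w$. Andrews' noncollapsing estimate \cite{An} holds with $w$ in place of $H$. So where the time derivative is not small, the flow behaves like a noncollapsed mean convex flow. Deriving regularity from touching balls goes back to Haslhofer and Kleiner \cite{HK}, and applying the strong maximum principle to a curvature quotient in a blow-up goes back to White \cite{W03}. The main new step, Lemma \ref{lem back}, carries an almost maximal value of such a quotient from an arbitrarily small scale to any larger one. It requires no knowledge of the scales in between. Section \ref{sec horizontal} determines the Morse index where the graph is horizontal. We then apply Morse theory to the time function, as in \cite{W13}, and remove the remaining critical points by Lebesgue's theorem on monotone functions.

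\section{Cylindrical singularities}\label{sec cyl}

We prove Theorem \ref{thm critical} by passing to limits of smooth graphs. Besides Huisken's monotonicity formula \cite{Hu} and the compactness theorem for Brakke flows \cite{Il}, we use three known facts.
\begin{enumerate}[(A)]
\item If smooth properly embedded flows converge to a Brakke flow that has Gaussian density one at a point, then the convergence is smooth with multiplicity one near that point \cite{W05}.
\item A smooth, complete, embedded, non-flat shrinker with polynomial area growth and $H\ge0$ is a round sphere or cylinder \cite[Theorem 0.17]{CM}.
\item The supports of two nonzero codimension one integral varifolds of finite entropy that are stationary for Gaussian area intersect \cite[Corollary C.4]{CCMS}.
\end{enumerate}

For $0<\eps<1$ let $u^\eps/\eps$ be the bounded solution of \eqref{GMCF} on $\R^{n+1}$ with initial data $u_0/\eps$. Thus
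\[
 \p_tu^\eps=\Big(\delta_{ij}-\frac{u^\eps_iu^\eps_j}{\eps^2+|Du^\eps|^2}\Big)u^\eps_{ij}.
\]
By \cite[Section 4]{ES}, $|Du^\eps|\le\sup|Du_0|$ and $u^\eps\to u$ locally uniformly. Let $u_\infty$ be the value of $u_0$ near infinity. The barriers $u_\infty\pm Ce^{t-\langle x,e\rangle}$, $|e|=1$, give
\begin{equation}\label{decay}
 |u^\eps-u_\infty|\le Ce^{t-|x|}.
\end{equation}
So the convergence is uniform on bounded time intervals. All statements below also apply to $-u$ and $-u^\eps$.

The graphs of $u^\eps/\eps$ have dimension $N=n+1$. We write $z$ for the vertical coordinate. By the coarea formula, the initial graphs have area ratios bounded independently of $\eps$. Hence the flows have entropy at most some $\Lambda$ independent of $\eps$.

Let $\nu$ be the upward normal. Let $A$, $H$ and $\kappa_1$ be the second fundamental form, the mean curvature and the smallest principal curvature, with signs such that the velocity is $H\nu$. Write $\Box=\p_t-\Delta$ along the flow and $P_r(x,t)=B_r(x)\times(t-r^2,t+r^2)$. The function
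\[
 w=\frac{\langle\nu,e_z\rangle}{\eps}=\frac1{\sqrt{\eps^2+|Du^\eps|^2}}
\]
satisfies
\begin{equation}\label{jacobi}
 \Box w=|A|^2w,\qquad H/w=\p_tu^\eps .
\end{equation}

Suppose $\eps_i\to0$ and $Y_i\to X=(x,t)$, where $t>0$ and $s=u(X)\in(-s_0,s_0)$. Put $s_i=u^{\eps_i}(Y_i)$, and let $M^i$ be the flow of the graphs of $(u^{\eps_i}-s_i)/\eps_i$. After passing to a subsequence, $M^i$ converges to a Brakke flow $\mu$. Its support contains $\hat X=(x,0,t)$. We call $\hat X$ regular if the convergence is smooth with multiplicity one near $\hat X$.

\begin{proposition}\label{prop cyl}
In this situation:
\begin{enumerate}[(i)]
\item If $\p_tu^{\eps_i}(Y_i)\ge\delta>0$, then either $\hat X$ is regular, or $\mu$ has a tangent flow at $\hat X$ which is a multiplicity one cylinder $\S^j\times\R^{n-j}\times\R e_z$.
\item Suppose $s$ is not extremal. If $\hat X$ is regular, then so is $X$. If $\mu$ has a tangent flow as in (i), then $X$ is a cylindrical singularity of type $j$.
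\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm critical}]
If the Lipschitz constants do not tend to zero, there are $\delta>0$, $\eps_i\to0$ and $Y_i\to X$ such that $|Du^{\eps_i}(Y_i)|\ge\delta$ for all $i$, or $|\p_tu^{\eps_i}(Y_i)|\ge\delta$ for all $i$. In the first case $w\le1/\delta$ at the corresponding points of $M^i$, so $\hat X$ is regular by Lemmas \ref{lem balls} and \ref{lem reg} below. In the second case Proposition \ref{prop cyl}(i) applies to $u$ or to $-u$. In both cases Proposition \ref{prop cyl}(ii) contradicts the assumption on $X$.
\end{proof}

We turn to the estimates behind the proposition. In the next definition and four lemmas, $x$ and $y$ denote points of $\R^{N+1}$. Put $C_0=\sup|D^2u_0|$.

\begin{definition}
A smooth, oriented, properly embedded mean curvature flow $(M_t)_{t\ge t_0}$ in $\R^{N+1}$, or an eternal one, together with a bounded positive solution $w$ of $\Box w=|A|^2w$, is \emph{admissible} if its entropy is at most $\Lambda$ and
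\begin{equation}\label{balls}
 2\,|\langle y-x,\nu(x,t)\rangle|\le C_0\,w(x,t)\,|y-x|^2\qquad\text{for all }x,y\in M_t .
\end{equation}
\end{definition}

Condition \eqref{balls} says that the two open balls of radius $1/(C_0w)$ tangent at $x$ are disjoint from $M_t$. In particular $|A|\le\sqrt N C_0w$. When a flow is magnified by the factor $1/r$, we replace $w$ by $rw$. This preserves admissibility and the quotients $H/w$ and $\kappa_1/w$.

\begin{lemma}[touching balls]\label{lem balls}
The graphs of $u^\eps/\eps$ are admissible.
\end{lemma}

\begin{proof}
At $t=0$, let $x,y$ lie over $x',y'\in\R^{n+1}$. Then
\[
 \langle y-x,\nu\rangle=w\,\big(u_0(y')-u_0(x')-\langle Du_0(x'),y'-x'\rangle\big),
\]
and Taylor's formula gives \eqref{balls}. The functions
\[
 Z_\pm(x,t)=\sup_{y\neq x}\ \pm2\langle y-x,\nu\rangle/|y-x|^2
\]
are viscosity subsolutions of $\Box Z=|A|^2Z$ \cite{An,ALM}. The proof of this is a computation at a maximizing pair, which may lie on the diagonal. It applies wherever $Z_\pm>0$, because there the supremum is attained. By \eqref{decay} and interior estimates, $Z_\pm\to0$ at spatial infinity, uniformly on bounded time intervals. Since $w$ is bounded below, the maximum principle gives $Z_\pm\le C_0w$.
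\end{proof}

\begin{lemma}[local regularity]\label{lem reg}
There is $c=c(N,\Lambda,C_0)>0$ with the following property. Let $Y$ be a point at time $t$ of an admissible flow that is defined on $[t-r^2,\infty)$, and suppose $r\,w(Y)\le c$. Then in $P_{r/2}(Y)$ the flow is a single graph over the tangent plane at $Y$, with gradient at most $1$ and $|\nabla^lA|\le C_l\,r^{-1-l}$ for all $l\ge0$.
\end{lemma}

\begin{proof}
Consider admissible flows $M^i$ with $r=1$, $Y=(0,0)$ and $w_i(Y)\to0$. It suffices to show that a subsequence converges smoothly to a multiplicity one plane for $-1<t<3$.

The function $(2w_i(Y)-w_i)_+$ is a bounded subsolution of the heat equation. By the weighted monotonicity formula, the set $\{w_i<2w_i(Y)\}\subset M^i_{-1}$ has Gaussian measure at least $1/2$. By the entropy bound it contains a point $x_i$ with $|x_i|\le C(N,\Lambda)$. The radii of the two balls tangent at $x_i$ tend to infinity.

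Magnify the flows about $(x_i,-1)$ by any factors $1/\varrho_i$ with $0<\varrho_i\le2$, so that this point becomes $(0,0)$. Comparison with the two shrinking balls shows that every limit Brakke flow is supported in a fixed hyperplane $\Pi$ for $t>0$. For almost every $t$ it is an integral varifold with locally integrable mean curvature. By the constancy theorem it equals $\Pi$ with a constant integer multiplicity $k(t)$. By Brakke's inequality the measures are nonincreasing in $t$.

Define
\[
 \theta_i(\varrho)=(4\pi\varrho^2)^{-N/2}\int_{M^i_{-1+\varrho^2}}e^{-|x-x_i|^2/4\varrho^2}.
\]
This function is continuous and tends to $1$ as $\varrho\to0$. Suppose that, for infinitely many $i$, it reaches $3/2$ at a first radius $\varrho_i\le2$. Magnifying by $1/\varrho_i$ gives a limit with $k(t)\le3/2$, hence $k(t)\le1$, for almost every $t<1$. The limit measure at $t=1$ is then at most the area measure of $\Pi$. This contradicts $\theta_i(\varrho_i)=3/2$.

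So $\theta_i<3/2$ on $(0,2]$ for large $i$. Taking $\varrho_i=1$, we find that the limit of $M^i$ is a plane of multiplicity at most one for $-1<t<3$. By (A) the convergence is smooth. The limit is not empty because $Y$ lies on every $M^i$.
\end{proof}

In the next two lemmas, $J$ denotes either $H$ or $-\kappa_1$.

\begin{lemma}[passing to a larger scale]\label{lem back}
For every $\delta>0$ there is $K=K(\delta,N,\Lambda,C_0)\ge1$ with the following property. Consider an admissible flow that is defined for $t\ge-K-1$ and passes through $Y=(0,0)$. Let $Q$ be its part in $\overline{B_K}\times[-K,0]$. Suppose $m\ge\delta$, $0<\eta\le\delta/6$ and
\[
 J/w\le m\ \text{ on }Q,\qquad (J/w)(Y)\ge m-\eta,\qquad w(Y)\ge1 .
\]
Then there is a point $Y'\in Q$ with $w(Y')=1$ and $(J/w)(Y')\ge m-3\eta$.
\end{lemma}

\begin{proof}
Put $f=\log w$ and $\L=\Box-2\langle\nabla f,\nabla\,\cdot\,\rangle$. Every smooth function $g$ satisfies
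\begin{equation}\label{quotient}
 \L(g/w)=(\Box g-|A|^2g)/w .
\end{equation}
On the compact set $Q\cap\{w\ge1\}$ consider
\[
 F=\frac Jw+2\eta\Big(\frac1w+\psi\Big),\qquad \psi=1-\frac{2|x|^2}{K^2}+\frac{2t}K .
\]
We have $F(Y)\ge m+\eta$, whereas $F\le m$ where $|x|=K$ or $t=-K$. So $F$ attains its maximum at a point $Y'$ with $|x|<K$ and $t>-K$. Since $1/w+\psi\le2$, we have $J/w\ge m-3\eta\ge\delta/2$ at $Y'$. It remains to exclude $w(Y')>1$.

Suppose $w(Y')>1$. If $J=-\kappa_1$, replace $J$ by $-A(e,e)$, where $e$ is a unit vector field that is an eigenvector for $\kappa_1$ at $Y'$ and is extended by parallel transport in space and time. Then $F$ still has a local maximum at $Y'$. In both cases $J$ is now smooth, and at $Y'$
\[
 \Box J=|A|^2J,\qquad |\nabla J|\le C|\nabla A|\le Cw^2,
\]
by Lemma \ref{lem reg}. The equation $\nabla F=0$ reads
\[
 \Big(\frac Jw+\frac{2\eta}w\Big)\nabla f=\frac{\nabla J}w+2\eta\nabla\psi .
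\]
Hence $|\nabla f|\le Cw$, where $C$ may depend on $\delta$ but not on $K$. It follows that
\[
 \L\psi\le\frac2K+\frac{4N}{K^2}+\frac{8|\nabla f|}K\le\frac{Cw}K .
\]
Moreover $|A|\ge J/\sqrt N\ge\delta w/(2\sqrt N)$. Applying \eqref{quotient} with $g=J$ and $g=1$, we obtain
\[
 0\le\L F=2\eta\Big(-\frac{|A|^2}w+\L\psi\Big)\le2\eta\,w\Big(-\frac{\delta^2}{4N}+\frac CK\Big).
\]
This is false if $K$ is large.
\end{proof}

\begin{lemma}[rigidity]\label{lem rigid}
Let $R_i\to\infty$. Let $M^i$ be admissible flows, defined for $t\ge-R_i$, that converge to a Brakke flow which equals $\sqrt{-t}\,V$ for $t<0$. Suppose there are points $Y_i=(x_i,t_i)\to(0,0)$ on $M^i$ and numbers $m_i\to m>0$ with
\[
 w_i(Y_i)\ge1,\qquad (J/w_i)(Y_i)\to m,\qquad J/w_i\le m_i\ \text{ in }B_{R_i}\times[-R_i,t_i].
\]
Then, along a subsequence:
\begin{enumerate}[(i)]
\item Near some point at a negative time, the convergence is smooth with multiplicity one and the limit has $J>0$.
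\item If $J=H$, then $V$ is a multiplicity one cylinder $\S^j\times\R^{N-j}$ with $1\le j\le N$. The normals converge to its inner normal, and $w_i\to H/m$ locally uniformly at all sufficiently negative times.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{lem back}, centred at $Y_i$, gives a bounded sequence of points $Y_i'$, at times at most $t_i$, with $w_i(Y'_i)=1$ and $J(Y_i')\to m$. We may assume $Y_i'\to Y'=(x',t')$, where $t'\le0$. By Lemma \ref{lem reg}, the convergence is smooth with multiplicity one in a neighbourhood of $Y'$. The limit has $J(Y')=m$, so $J>0$ also at nearby earlier points. This proves (i).

Now let $J=H$. Consider the set of points near which $V$ is a smooth hypersurface of multiplicity one. For $t_*<t'$ close to $t'$, the sheet near $Y'$ at time $t_*$ lies in $\sqrt{-t_*}\,\Sigma$ for some component $\Sigma$ of this set, and $H\not\equiv0$ on $\Sigma$. By (A), the flows converge smoothly near $\sqrt{-t}\,\Sigma$ for $t<0$.

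The functions $g_i=m_iw_i-H$ solve $\Box g_i=|A|^2g_i$. They are nonnegative in $B_{R_i}\times[-R_i,t_i]$, and $g_i(Y'_i)\to0$. Apply the parabolic Harnack inequality, first near $Y'$ and then along $\Sigma$. It gives $g_i\to0$, that is, $w_i\to H/m$, locally uniformly on $\sqrt{-t}\,\Sigma$ for $t<t_*$. In particular $H\ge0$ on $\Sigma$.

The shrinker equation gives $H\le|x|/2$ on $\Sigma$. Fix $t<t_*$ and a bounded subset of $\sqrt{-t}\,\Sigma$. On this subset $\lim w_i$ is bounded. By Lemma \ref{lem reg}, the limit is a single smooth sheet in a ball of uniform radius about each of its points. Hence $\Sigma$ is closed in $\R^{N+1}$. By (B) it is a cylinder, and $H>0$ means that $\nu$ is the inner normal. Finally, $V-|\Sigma|$ is stationary for Gaussian area and its support is disjoint from $\Sigma$. By (C) it vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop cyl}]
(i) Pass to a subsequence such that
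\[
 m(r)=\lim_{i\to\infty}\ \sup_{M^i\cap P_r(\hat X)}H/w
\]
exists for every rational $r>0$. Let $m=\lim_{r\to0}m(r)$. By \eqref{jacobi} and \eqref{balls}, $\delta\le m\le NC_0$. Along a sequence of integers $l\to\infty$, the blow-ups of $\mu$ at $\hat X$ by the factors $l^2$ converge to a tangent flow. Choose $i=i(l)$ so large that:
\begin{itemize}
\item the blow-ups of $M^{i(l)}$ by $l^2$ converge to the same tangent flow, and $\eps_{i(l)}\le l^{-3}$;
\item $H/w\le m(1/l)+1/l$ on $M^{i(l)}\cap P_{1/l}(\hat X)$;
\item $H/w\ge m-1/l$ at some point $Y^*_l\in M^{i(l)}\cap P_{l^{-3}}(\hat X)$.
\end{itemize}
After the blow-up, the points $Y_l^*$ converge to $(0,0)$, and the Jacobi field is $\tilde w=l^{-2}w$.

If $\tilde w(Y^*_l)<1$ for infinitely many $l$, then by Lemma \ref{lem reg} the tangent flow is smooth with multiplicity one near $(0,0)$. So $\mu$ has density one at $\hat X$, and $\hat X$ is regular by (A). Otherwise Lemma \ref{lem rigid} shows that the tangent flow is a multiplicity one cylinder. The cylinder is vertical, because $\langle\nu,e_z\rangle=\eps_{i(l)}l^2\tilde w\to0$ on it.

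(ii) The slice $M^i\cap\{z=0\}$ is the set $\{u^{\eps_i}=s_i\}$. Since $s$ is not extremal, $u-s$ takes both signs in every neighbourhood of every point of $\{u=s\}$ with $t>0$. Therefore these slices converge to $\{u=s\}$, locally in the Hausdorff sense in spacetime.

Suppose $\hat X$ is regular. If the smooth limit near $\hat X$ were not vertical, its projection would contain an open set on which $u=s$, and $s$ would be extremal. So it is vertical, the slices converge smoothly, and $X$ is regular.

Suppose instead that the blow-ups of $\mu$ by factors $1/r_l$ converge to a vertical cylinder of multiplicity one. Fix a compact subset of $\{t<0\}$. By (A), for large $l$ and all $i\ge i_0(l)$, the blow-up of $M^i$ by $1/r_l$ is a single sheet on this set, and it is as close as we like to the cylinder in any $C^k$ norm. The same then holds for the slices. Letting $i\to\infty$, it holds for the blow-up of $\{u=s\}$.
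\end{proof}

\section{Horizontal points of the graphs}\label{sec horizontal}

At a spatial critical point of $u^\eps$ the graph is horizontal. We show that the Hessian at such a point detects the type of the nearby singularity, provided that the time derivative is not small.

\begin{proposition}\label{prop index}
Let $\eps_i\to0$ and $Y_i\to X=(x,t)$, where $t>0$ and $s=u(X)\in(-s_0,s_0)$. Suppose that
\[
 Du^{\eps_i}(Y_i)=0,\qquad \p_tu^{\eps_i}(Y_i)\ge\delta>0,
\]
and that $D^2u^{\eps_i}(Y_i)$ has at most $k$ positive eigenvalues. Then there is $j$ with $1\le j<k$ and $\lambda_j\le\lambda(M^s)$. If $s$ is not extremal, $X$ is a cylindrical singularity of type $j$.
\end{proposition}

\begin{proof}
{\bf 1.\ The tangent flow.}
Let $M^i$, $\mu$ and $\hat X$ be as in Section \ref{sec cyl}, and let $\hat Y_i\to\hat X$ be the points of $M^i$ over $Y_i$. There $w=1/\eps_i$ and $H\ge\delta/\eps_i$, so $\hat X$ is not regular. By Proposition \ref{prop cyl}, $\mu$ has a cylindrical tangent flow at $\hat X$, with spherical factor $\S^j$ say. Its Gaussian density at $\hat X$ is $\lambda_j$. The initial graphs converge smoothly to $M^s\times\R$, so monotonicity gives $\lambda_j\le\lambda(M^s)$. It remains to prove $j<k$.

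{\bf 2.\ The blow-up at scale $\eps_i$.}
Magnify $M^i$ about $\hat Y_i$ by $1/\eps_i$. The Jacobi field becomes $w=\langle\nu,e_z\rangle\le1$. By \eqref{balls} and interior estimates, a subsequence converges smoothly with multiplicity one to an eternal flow of bounded curvature. Let $(N_t)$ be its component through $(0,0)$. At this point $\nu=e_z$ and $H\ge\delta$, and $A=\lim D^2u^{\eps_i}(Y_i)$ has at most $k$ positive eigenvalues.

The flow $(N_t)$ satisfies \eqref{balls} with $w=\langle\nu,e_z\rangle\ge0$. We have $w>0$ for $t\ge0$ by the strong maximum principle. If $w$ vanished at a point at an earlier time, then by \eqref{balls} the flow would be a vertical plane at that time, and hence at all later times. So $w>0$ everywhere, and $(N_t)$ is admissible. Being a blow-up limit at $\hat X$, it has entropy at most $\lambda_j$, by monotonicity.

{\bf 3.\ The blow-down.}
Put
\[
 m=\sup_{t\le0}H/w,\qquad m'=\sup_{t\le0}(-\kappa_1/w).
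\]
Both are finite, and $m\ge\delta$. Choose sequences of points $Z_l$ and $Z_l'$ along which these suprema are approached. Shrink the flow by factors $r_l\to\infty$ that grow so fast that the images of $Z_l$ and $Z'_l$ tend to $(0,0)$ and that $r_lw\ge1$ at both points. A subsequence converges to a flow that is self-shrinking for $t<0$.

By Lemma \ref{lem rigid}(ii), the limit is a multiplicity one cylinder $\S^{j'}\times\R^{N-j'}$, oriented by its inner normal. It is vertical, since $r_l\langle\nu,e_z\rangle\to H/m$ on it. Its entropy satisfies $\lambda_{j'}\le\lambda_j$, so $j\le j'$.

If $m'$ were positive, Lemma \ref{lem rigid}(i) would give a point of this cylinder with $\kappa_1<0$. Therefore $A\ge0$ on $N_t$ for $t\le0$.

{\bf 4.\ Splitting.}
We have $A\ge0$ and $\Box A=|A|^2A$, and $A$ has rank at most $k$ at $(0,0)$. By Hamilton's strong maximum principle \cite[Section 8]{Ha}, the rank is at most $k$ at all earlier points. Moreover, for all sufficiently negative times, $N_t$ is invariant under translations along a fixed subspace $E$ with $\dim E\ge N-k$.

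For $e\in E$, the function $\langle\nu,e\rangle$ is a bounded Jacobi field on a flow of bounded curvature, and it vanishes at early times. Hence it vanishes at $(0,0)$, which means $E\perp e_z$. The cylinder of Step 3 is thus invariant along $E\oplus\R e_z$. This gives $N-j'\ge N-k+1$, and so $j\le j'<k$.
\end{proof}

\section{The topology of the shadow}\label{sec top}

In this section we prove Theorem \ref{thm main}. We need the following form of Morse theory on manifolds with boundary (see, e.\,g., \cite{GM}).

\begin{lemma}\label{lem morse}
Let $v$ be continuous on $\R^{n+1}\times[t_1,t_2]$, smooth near $\{v=0\}$, and bounded away from zero outside a compact set. Let $Z=\{v=0,\ Dv=0\}$. After a compactly supported perturbation of $v$ that is arbitrarily small in $C^2$, the set $E=\{v\ge0\}$ has the following properties.
\begin{enumerate}[(i)]
\item Suppose $D^2v$ has more than $k$ positive eigenvalues on $Z\cap\{\p_tv\ge0\}$. Then, up to homotopy, $E$ arises from its slice at $t_1$ by attaching finitely many cells of dimension greater than $k$.
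\item Suppose $D^2v$ has more than $k$ negative eigenvalues on $Z\cap\{\p_tv\le0\}$. Then, up to homotopy, $E$ arises from its slice at $t_2$ by attaching finitely many cells of dimension at most $n-k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near its zero set, replace $v$ by $v-a_0-\langle a,x\rangle$. Here $(a_0,a)$ is a small regular value of the map $(x,t)\mapsto(v-\langle x,Dv\rangle,Dv)$ that is not attained at $t_1$ or $t_2$. Such values exist by Sard's theorem. The Jacobian of this map is $\pm\,\p_tv\det D^2v$. So $Z$ is now finite, and $\p_tv\ne0$ and $\det D^2v\neq0$ on $Z$. By compactness, the hypotheses of (i) and (ii) persist.

The function $t$ has no interior critical points on $E$, and its critical points on $\{v=0\}$ are the points of $Z$. Near such a point $\{v=0\}$ is a graph $t=g(x)$ with $D^2g=-D^2v/\p_tv$ at the critical point. If $\p_tv<0$, then locally $E=\{t\le g\}$, and the homotopy type of $E\cap\{t\le\tau\}$ does not change as $\tau$ passes the critical value. If $\p_tv>0$, then locally $E=\{t\ge g\}$, and a cell is attached. Its dimension is the index of $g$, which is the number of positive eigenvalues of $D^2v$. This proves (i). Reversing time gives (ii).
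\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
By symmetry we treat $W=W_s$, where $W_\sigma=\{u>\sigma\}$.

{\bf 1.\ The exceptional values.}
Let $p<q$ be positive rationals. Let $\phi\colon D^l\to\R^{n+1}\times(p,q)$ be a map of a cube which is piecewise linear with rational data. For $\sigma<\min u\circ\phi$, let $T(\sigma)$ be the infimum of all $\tau\in(p,q]$ such that $\phi$ is homotopic in $W_\sigma(p,q)$, relative to $\p D^l$, to a map into $W_\sigma(p,\tau)$. The function $T$ is nondecreasing, and there are countably many such functions.

We add to this family the functions obtained by reversing the direction of time in the definition, and the extinction time
\[
 T_{\rm ext}(\sigma)=\sup\{t\colon\max u(\cdot,t)\ge\sigma\}.
\]
These are monotone, too. By Lebesgue's theorem, almost every $s$ has the following property: it is not extremal, and each function of the family that is defined near $s$ has a finite derivative at $s$. Fix such an $s$.

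{\bf 2.\ Proof of (i).}
Consider a map $\phi\colon(D^l,\p D^l)\to(W(a,b),W(a,a'))$ with $l\le k$. Both sets are open, so we may assume that $\phi$ is as in Step 1, with $a<p<a'$ and $q<b$. We have to show that $T(s)<a'$. Suppose instead that $T_0:=T(s)\in[a',q)$, and let $\delta>0$.

There is no cylindrical singularity of type $j<k$ on $\{u=s\}$ at time $T_0$. By Proposition \ref{prop index} and \eqref{decay}, there is $\eta_0>0$ such that for $\eps\le\eta_0$ the Hessian $D^2u^\eps$ has more than $k$ positive eigenvalues at every point with
\[
 |t-T_0|\le\eta_0,\qquad|u^\eps-s|\le\eta_0,\qquad Du^\eps=0,\qquad\p_tu^\eps\ge\delta .
\]
Let $\eta>0$ be so small that $(1+3\delta)\eta\le\eta_0$, that $[T_0-\eta,T_0+\eta]\subset(p,q)$, and that $\phi(\p D^l)\subset\{t<T_0-\eta\}$. On the time interval $[T_0-\eta,T_0+\eta]$ define
\[
 v=u^\eps-s+2\delta\eta-\delta(t-T_0),\qquad E=\{v\ge0\},\qquad\sigma=s-4\delta\eta .
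\]
If $\eps$ is small enough, then
\[
 W_s\cap\{|t-T_0|\le\eta\}\subset E\subset W_\sigma ,
\]
and these inclusions survive small perturbations of $v$. Since $\p_tv=\p_tu^\eps-\delta$, Lemma \ref{lem morse}(i) applies. Put $G=W_\sigma\cap\{p<t\le T_0-\eta\}$. This set contains the bottom slice of $E$, so the pair $(G\cup E,G)$ is $k$-connected.

By the definition of $T_0$, we can deform $\phi$ within $W_s(p,q)$ into $W_s(p,T_0+\eta)$, which is a subset of $G\cup E$. We can then deform it within $G\cup E\subset W_\sigma(p,q)$ into $G$. Both deformations fix the boundary. Consequently
\[
 T(s-4\delta\eta)\le T(s)-\eta\qquad\text{for all small }\eta .
\]
So $T'(s)\ge1/(4\delta)$. As $\delta$ was arbitrary, this contradicts the choice of $s$.

{\bf 3.\ Proof of (ii).}
By (i), for every $k$ the pair $(W(a,b),W(a,b'))$ is $k$-connected.

Now let $T_0\in(a,b)$ and $\delta>0$. Apply Proposition \ref{prop index} to $u$ and to $-u$, with $k=n+1$. For small $\eps$ there are no points with $Du^\eps=0$ and $|\p_tu^\eps|\ge\delta$ at which $t$ is close to $T_0$ and $u^\eps$ is close to $s$. This statement is symmetric under time reversal, and it is all that Step 2 requires. Running Step 2 with time reversed shows that $(W(a,b'),W(a',b'))$ is $k$-connected for every $k$.

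Thus $W(a',b')\subset W(a,b)$ is a weak homotopy equivalence between open subsets of Euclidean space. By Whitehead's theorem it is a homotopy equivalence.

{\bf 4.\ Proof of (iii).}
Let $X=(x,T_0)\in\{u=s\}$ with $T_0=T_{\rm ext}(s)$. Since $T_{\rm ext}$ has a finite derivative at $s$, there is $C>0$ such that $T_{\rm ext}(s-\eta)<T_0+C\eta$ for small $\eta>0$. Hence
\[
 u(x,T_0+C\eta)<u(X)-\eta .
\]
By Theorem \ref{thm critical}, $X$ is regular or a cylindrical singularity. It is not regular, because $\{u=s\}$ is empty for $t>T_0$.
\end{proof}

\section{Hypersurfaces of low entropy}\label{sec entropy}

An entropy bound restricts the singularities of all nearby levels at once. This allows us to apply Lemma \ref{lem morse} to the whole flow, in both time directions.

\begin{proof}[Proof of Theorem \ref{thm entropy}]
{\bf 1.\ Strict inequality.}
We may assume $\lambda(M)<\lambda_k$. Indeed, if $M$ is not a shrinker up to translation and scaling, then flowing for a short time strictly decreases its entropy. If it is a shrinker other than the round sphere, a small perturbation does so \cite[Theorem 0.12]{CM}. The round sphere has entropy $\lambda_n<\lambda_k$. None of these changes affects the isotopy class.

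Choose $0<\sigma<s_0/4$ such that $\lambda(M^s)<\lambda_k$ for $|s|\le4\sigma$. By comparison with spheres, there is $T$ with $u(\cdot,T)\equiv u_\infty<-2s_0$. Put $\delta=\sigma/T$.

{\bf 2.\ The Hessian.}
We claim that, for small $\eps$ and for either choice of $\tilde u=\pm u^\eps$, the Hessian $D^2\tilde u$ has at least $k+2$ positive eigenvalues at every point with
\[
 0\le t\le T,\qquad|\tilde u|\le4\sigma,\qquad D\tilde u=0,\qquad\p_t\tilde u\ge\delta .
\]
Otherwise there are $\eps_i\to0$ and points violating the claim. By \eqref{decay} we may assume that they converge to some $(x,t)$. Let $s=u(x,t)$.

The curvature of the graphs at these points tends to infinity. On the other hand, the vertically translated initial graphs converge smoothly to $M^s\times\R$. By pseudolocality \cite{CY}, their curvature stays locally bounded for a definite time. Hence $t>0$. Proposition \ref{prop index} now gives $j\le k$ with $\lambda_k\le\lambda_j\le\lambda(M^s)$, a contradiction.

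{\bf 3.\ Two collars.}
Fix a small $\eps$. In $\R^{n+1}\times[0,T]$ consider
\[
 E=\{|u^\eps|\le4\sigma-\delta t\},\qquad E'=\{|u^\eps|\le\sigma+\delta t\}.
\]
Then $M\times\{0\}\subset E'\subset E$. The slice of $E$ at $t=0$ is a collar of $M$, and the slice of $E'$ at $t=T$ is empty. All of this is stable under small perturbations.

Near its boundary, $E$ is defined by $v=\tilde u+4\sigma-\delta t$ for one choice of sign, and $\p_tv\ge0$ means $\p_t\tilde u\ge\delta$. By Step 2 and Lemma \ref{lem morse}(i), $E$ arises from $M$ by attaching cells of dimension at least $k+2$. So $H_i(M)\to H_i(E)$ and $\pi_i(M)\to\pi_i(E)$ are injective for $i\le k$.

Near its boundary, $E'$ is defined by $v=\tilde u+\sigma+\delta t$, and $\p_tv\le0$ means $\p_t(-\tilde u)\ge\delta$. At the relevant points $D^2v$ therefore has at least $k+2$ negative eigenvalues. By Lemma \ref{lem morse}(ii), $E'$ is homotopy equivalent to a finite complex of dimension at most $n-k-1$.

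{\bf 4.\ Conclusion.}
The injective maps of Step 3 factor through $H_i(E')$ and $\pi_i(E')$. Hence $H_i(M;\Z)=0$ for $n-k\le i\le k$. If $k=n-2$, then $\pi_1(M)$ embeds in the fundamental group of a graph, so it is free. If $k=n-1$, then the components of $E'$ are contractible. So $\pi_i(M)=0$ for $1\le i\le n-1$, and $M$ is a homotopy sphere.

In the last case, the compact region bounded by $M$ is simply connected by van Kampen's theorem and acyclic by the Mayer--Vietoris sequence. It is thus contractible, with simply connected boundary. For $n\ge5$ it is diffeomorphic to a disc by the $h$-cobordism theorem \cite[\S9]{Mi}. Every smoothly embedded disc in $\R^{n+1}$ is isotopic to a round one, and this completes the proof.
\end{proof}

\end{document}
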